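\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Proj}{\mathscr P}
\newcommand{\bB}{\mathbb B}
\newcommand{\cC}{\mathbb C}
\newcommand{\hH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{def}

\begin{document}

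\title{$\omega$-categorical structures that cannot avoid height~1 identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dichotomy conjecture for Constraint Satisfaction Problems (CSPs) of reducts
of finitely bounded homogeneous structures ties tractability to the
\emph{local} satisfaction of non-trivial height~1 identities. Bodirsky, Mottet,
Ol\v{s}\'ak, Opr\v{s}al, Pinsker, and Willard showed that local and global
satisfaction differ for some $\omega$-categorical structures. Whether they can
differ within the range of the conjecture remained open.

We prove that they cannot. For every $k$ we give an explicit non-trivial
height~1 condition that holds globally in every $k$-dependent
$\omega$-categorical structure which does not pp-construct $\mathbb K_3$. This
covers all reducts of homogeneous structures in a finite relational signature,
with no Ramsey or boundedness assumption. It also covers all
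$\omega$-categorical NIP structures, and all $\omega$-categorical structures
that, for some $d$, have at most $2^{n^d}$ orbits of $n$-tuples for infinitely
many~$n$. By the known counterexamples, the condition has to depend on $k$, and
$n^d$ cannot be replaced by any superpolynomial function.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{constraint satisfaction problem} $\CSP(\bB)$ of a structure $\bB$ in a
finite relational signature asks whether a given finite structure maps
homomorphically to $\bB$. For finite $\bB$, its complexity is decided by the
identities that hold in the polymorphism clone $\Pol(\bB)$. If $\Pol(\bB)$ has a
minion homomorphism to the clone $\Proj$ of projections, the problem is
NP-complete. Otherwise $\bB$ has a polymorphism satisfying the height~1 identity
$s(x,y,x,z,y,z)\approx s(y,x,z,x,z,y)$ \cite{Sig10,BOP18}, and the problem is
in~P by the theorem of Bulatov and Zhuk \cite{Bul17,Zhu20}.

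Bodirsky and Pinsker conjectured a similar dichotomy for a large class of
infinite structures (see \cite{BPP21}). We state it in the form proposed in
\cite{BOP18}, which is equivalent to the original one by \cite{BKOPP19}.

\begin{conjecture}\label{conj:BP}
Let $\bB$ be a first-order reduct, in a finite signature, of a finitely bounded
homogeneous structure. If $\Pol(\bB)$ has a uniformly continuous minion
homomorphism to $\Proj$, then $\CSP(\bB)$ is NP-complete. Otherwise it is in~P.
\end{conjecture}

The second case occurs exactly when each finite subset of the domain admits
polymorphisms that satisfy some non-trivial height~1 identities on that subset.
These identities may vary with the subset. The comparison with finite structures
leads to two questions, raised in \cite{BOP18,BP20} and studied in
\cite{BMOOPW}.
\begin{enumerate}
\item If $\Pol(\bB)$ has a minion homomorphism to $\Proj$, must it have a
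uniformly continuous one?
\item Is the second case of the conjecture described by fixed height~1
identities?
\end{enumerate}
Bodirsky, Mottet, Ol\v{s}\'ak, Opr\v{s}al, Pinsker, and Willard obtained two
negative results. The bound in~(b) is the one given by the proof of their
Lemma~5.6.

\begin{theorem}[{\cite[Theorems 1.3 and 1.4, Lemma 5.6]{BMOOPW}}]\label{thm:known}
\leavevmode
\begin{enumerate}
\item[(a)] Every non-trivial height~1 condition fails in some reduct of a
finitely bounded homogeneous structure which has a tractable CSP and satisfies
another non-trivial height~1 condition.
\item[(b)] Let $f$ be increasing and dominate every polynomial. There is an
$\omega$-categorical structure, with at most $3^{f(n)}$ orbits of $n$-tuples for
infinitely many $n$, whose polymorphism clone has a minion homomorphism to
$\Proj$ but no uniformly continuous one.
\end{enumerate}
\end{theorem}

The structures in~(b) have an infinite signature. Gillibert, Jonu\v{s}as,
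Kompatscher, Mottet, and Pinsker \cite{GJKMP} turned them into counterexamples
to Question~(1) in a finite signature. All these examples lie outside the range
of Conjecture~\ref{conj:BP}. Inside that range, positive answers were found in
special cases \cite{BKOPP19}, but to our knowledge the question has remained
open. The closest general positive results concern \emph{clone} homomorphisms.
Barto and Pinsker \cite{BP20} removed topology from the criterion for
pp-interpreting all finite structures with parameters. Recently, Karl and
Pinsker \cite{KP26} proved that clone homomorphisms to $\Proj$ are automatically
continuous for reducts of homogeneous Ramsey structures in a finite signature.
Their argument uses preservation of composition, which minion homomorphisms need
not have.

\subsection*{Contributions}

We answer Question~(1) positively in the whole range of the conjecture.

\begin{theorem}\label{thm:homogeneous}
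Let $\bB$ be a first-order reduct of a homogeneous structure in a finite
relational signature. If $\Pol(\bB)$ has a minion homomorphism to $\Proj$, then
it has a uniformly continuous one.
\end{theorem}

Homogeneity is not essential here. It suffices that $\bB$ is
\emph{$k$-dependent} for some $k$, in the sense of Shelah \cite{She14,CPT19}; the
case $k=1$ is NIP. For each $k$, Question~(2) then has a positive answer as
well. The following is our main result.

\begin{theorem}\label{thm:main}
For every $k\geq 1$ there is an explicit non-trivial height~1 condition
$\Sigma_k$ such that the following are equivalent for every $k$-dependent
$\omega$-categorical structure~$\bB$.
\begin{enumerate}
\item $\Pol(\bB)$ satisfies $\Sigma_k$.
\item $\Pol(\bB)$ has no minion homomorphism to $\Proj$.
\item $\Pol(\bB)$ has no uniformly continuous minion homomorphism to $\Proj$.
\item $\bB$ does not pp-construct $\mathbb K_3$.
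\item The model-complete core of $\bB$ has a pseudo-Siggers polymorphism.
\end{enumerate}
\end{theorem}

The new implication is (5)$\Rightarrow$(1). Reducts of homogeneous structures
with finitely many relations, all of arity at most $k$, are $k$-dependent for
$k\geq2$. For them, Conjecture~\ref{conj:BP} therefore says that $\CSP(\bB)$ is
in~P whenever $\Pol(\bB)$ satisfies $\Sigma_k$. That algorithmic statement
remains open. On the hardness side, any minion homomorphism to $\Proj$,
continuous or not, makes the CSP of a $k$-dependent $\omega$-categorical template
NP-hard.

\begin{corollary}\label{cor:growth}
Let $d\geq 1$, and let $\bB$ be $\omega$-categorical with at most $2^{n^d}$
orbits of $n$-tuples for infinitely many $n$. Then the five statements of
Theorem~\ref{thm:main} are equivalent for $k=d+1$.
\end{corollary}

These results complement both parts of Theorem~\ref{thm:known}. By~(a), no
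condition can serve for all $k$ at once. By~(b), the polynomial $n^d$ in
Corollary~\ref{cor:growth} cannot be replaced by any superpolynomial function.

The proof nests a pseudo-Siggers operation in itself many times, an idea taken
from \cite{BKOPP19}. The main step is combinatorial (Theorem~\ref{thm:gap}): for
a certain $(k+1)$-ary constraint, no relation that avoids large shattered grids
separates the assignments satisfying all copies of the constraint from those
violating most copies. For $k=1$ this is a statement about disambiguating
halfspaces with a margin. That problem was posed by Alon, Hanneke, Holzman, and
Moran \cite{AHHM21} and recently solved, in its Gap-Hamming form, by Bourneuf,
Kiladjian, and Thomass\'e \cite{BKT26}. We need all $k$, and our proof does not
use their theorem. It rests on topological recurrence in the style of
Furstenberg and Weiss \cite{FW78}. The constraint is inspired by the way private
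simultaneous message protocols mask their inputs \cite{FKN94}.

\subsection*{Outline}
Section~\ref{sec:prelims} fixes notation and states the results that we quote.
Section~\ref{sec:conditions} defines $\Sigma_k$ and studies the symmetries of the
underlying constraint. Section~\ref{sec:gap} proves the combinatorial theorem,
and Section~\ref{sec:topology} derives the results above.
Appendix~\ref{sec:appendix} gives a short proof of Theorem~\ref{thm:homogeneous},
with a smaller condition, that is independent of Section~\ref{sec:gap}.

\section{Notation and definitions}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$. All structures are relational and at most
countable.

\subsection{Structures, polymorphisms, minors}

We index the arguments of operations by arbitrary non-empty finite sets. An
\emph{$A$-ary polymorphism} of $\bB$ is a homomorphism $f\colon\bB^A\to\bB$. For
$\pi\colon A\to A'$, the \emph{minor} $f^\pi$ is the $A'$-ary operation
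$f^\pi(x)=f(x\circ\pi)$. Thus $(f^\pi)^{\pi'}=f^{\pi'\circ\pi}$. For
$S\subseteq B$, we write $f|_S$ for the restriction of $f$ to $S^A$, and say that
$f=g$ \emph{on $S$} if $f|_S=g|_S$. For finite $S$ we regard $f|_S$ as a finite
tuple over~$B$.

\subsection{Height 1 conditions and minion homomorphisms}

A \emph{height~1 condition} is a finite set of identities
$f^\pi\approx g^{\pi'}$, where $f$ and $g$ are function symbols. A clone
\emph{satisfies} it if the symbols can be interpreted in the clone so that all
identities hold, and satisfies it \emph{on $S$} if they can be made to hold
on~$S$. The condition is \emph{trivial} if it is satisfied by the clone $\Proj$
of projections on $\{0,1\}$. This means that one can choose a point $a_f$ in the
index set of each symbol $f$ so that $\pi(a_f)=\pi'(a_g)$ for every identity
$f^\pi\approx g^{\pi'}$.

A \emph{minion homomorphism} is an arity-preserving map $\xi$ between clones with
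$\xi(f^\pi)=\xi(f)^\pi$. It preserves the satisfaction of height~1 conditions. If
the target clone has a finite domain, $\xi$ is \emph{uniformly continuous} when
for each arity there is a finite set $S$ such that $\xi(f)$ depends only on
$f|_S$.

Let $E=\{(a,b)\in\Z_3^2\mid a\neq b\}$, and let $\lambda,\rho\colon E\to\Z_3$ be
the left and the right coordinate. An $E$-ary polymorphism $s$ is
\emph{pseudo-Siggers} if $\alpha_1\circ s^\lambda=\alpha_2\circ s^\rho$ for some
endomorphisms $\alpha_1,\alpha_2$. With $E$ suitably ordered, this is the usual
identity $\alpha_1s(x,y,x,z,y,z)\approx\alpha_2s(y,x,z,x,z,y)$.

\subsection{Logic and model theory}

A structure $\bB$ is \emph{$\omega$-categorical} if for each $n$ the number
$o_{\bB}(n)$ of orbits of $\Aut(\bB)$ on $B^n$ is finite. Its first-order
definable relations are then exactly the $\Aut(\bB)$-invariant ones. A structure
is \emph{homogeneous} if all isomorphisms between its finite substructures extend
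to automorphisms. A \emph{first-order reduct} of it has the same domain and
first-order definable relations.

An $\omega$-categorical structure $\cC$ is a \emph{model-complete core} if on
every finite set each endomorphism agrees with some automorphism. In that case an
endomorphism maps every finite tuple into its own orbit. Every
$\omega$-categorical structure is homomorphically equivalent to an
$\omega$-categorical model-complete core, unique up to isomorphism \cite{Bod07}.
Pp-constructions, defined in \cite{BOP18}, enter only through the next theorem.

\begin{theorem}[\cite{BOP18,BP20}]\label{thm:quoted}
Let $\bB$ be $\omega$-categorical.
\begin{enumerate}
\item $\Pol(\bB)$ has a uniformly continuous minion homomorphism to $\Proj$ if
and only if $\bB$ pp-constructs $\mathbb K_3$. If so, and if the signature is
finite, then $\CSP(\bB)$ is NP-hard.
\item If the model-complete core of $\bB$ has no pseudo-Siggers polymorphism,
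then $\bB$ pp-constructs $\mathbb K_3$.
\end{enumerate}
\end{theorem}

The following compactness argument is standard.

\begin{lemma}\label{lem:compact}
Let $\cC$ be $\omega$-categorical and homomorphically equivalent to $\bB$. If
$\Pol(\cC)$ satisfies a height~1 condition $\Sigma$ on every finite set, then
$\Pol(\bB)$ satisfies~$\Sigma$.
\end{lemma}

\begin{proof}
Exhaust $C$ by finite sets $S_1\subseteq S_2\subseteq\cdots$, and choose a
solution of $\Sigma$ on each~$S_n$. For fixed $j$, the values on $S_j$ of all
functions in a solution form a tuple of fixed length. By diagonalization, pass to
a subsequence along which, for every $j$, the orbit of this tuple is eventually
constant. Composing all functions of a solution with one automorphism gives a
solution again, so we can arrange inductively that the tuples themselves are
eventually constant. The pointwise limits are polymorphisms of $\cC$ that satisfy
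$\Sigma$. Finally, if $\iota\colon\cC\to\bB$ and $\kappa\colon\bB\to\cC$ are
homomorphisms, then $f\mapsto\iota\circ f(\kappa,\dots,\kappa)$ is a minion
homomorphism from $\Pol(\cC)$ to $\Pol(\bB)$.
\end{proof}

\begin{definition}
A relation $K\subseteq U_0\times\dots\times U_k$ \emph{shatters an $N$-grid} if
there are elements $b_{j,i}\in U_j$ for $j\in[k]$, $i\in[N]$, and $b_W\in U_0$
for $W\subseteq[N]^k$, such that for all $W$ and all $a\in[N]^k$
\[
(b_W,b_{1,a_1},\dots,b_{k,a_k})\in K\iff a\notin W.
\]
An $\omega$-categorical structure $\bB$ is \emph{$k$-dependent} if for every
$\Aut(\bB)$-invariant relation $K\subseteq B^{d_0}\times\dots\times B^{d_k}$
there is an $N$ such that $K$ shatters no $N$-grid.
\end{definition}

Up to complementing $W$, this is the usual definition \cite{CPT19}. If $K$
shatters no $N$-grid, then neither does its preimage under a product of maps
$U_j'\to U_j$. We also need two well-known sources of $k$-dependence.

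\begin{lemma}\label{lem:dependent}
An $\omega$-categorical structure $\bB$ is $k$-dependent in each of the following
cases.
\begin{enumerate}
\item $\liminf_{n}n^{-k}\log o_{\bB}(n)=0$.
\item $k\geq2$ and $\bB$ is a first-order reduct of a homogeneous structure $\hH$
with finitely many relations, all of arity at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that an invariant $K$ shatters an $N$-grid for every $N$, and let
$d=\max_j d_j$. Concatenating $b_W$ with all the $b_{j,i}$ gives $2^{N^k}$ tuples
of a common length at most $d(kN+1)$, in pairwise distinct orbits. As $o_{\bB}$
is non-decreasing, $\log_2 o_{\bB}(n)\geq\lfloor (n-d)/(dk)\rfloor^k$ for large
$n$, which excludes~(1). In case~(2), the tuples are pairwise distinguished by
atomic formulas of $\hH$, including equalities, that involve an entry of~$b_W$.
There are only $O(N^{k-1})$ such formulas, a contradiction for large~$N$.
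\end{proof}

\subsection{Combinatorial lines}

A \emph{line} in $\Lambda^m$ is given by a non-empty set $L\subseteq[m]$ and a
fixed letter at each position outside $L$. It consists of the words obtained by
writing one and the same letter of $\Lambda$ at all positions of $L$.

\begin{theorem}[Hales--Jewett \cite{HJ63}]\label{thm:HJ}
For every finite alphabet $\Lambda$ and every $r$ there is an $m$ such that every
$r$-colouring of $\Lambda^m$ has a monochromatic line.
\end{theorem}

\section{Siggers-like conditions associated with a constraint}\label{sec:conditions}

Fix $k\geq1$. Let $\cF$ be the vector space of all functions $\Z_2^k\to\Z_2$. For
$j\in[k]$, let $\cF_j$ be the subspace of functions that do not depend on the
$j$-th argument. Put
\[
\Omega_0=\cF,\qquad \Omega_j=\Z_2\times\cF_j\quad(j\in[k]),\qquad
\Omega=\Omega_0\times\dots\times\Omega_k,
\]
and let $p_j\colon\Omega\to\Omega_j$ be the projections. An element
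$\omega=(q_0,(x_1,q_1),\dots,(x_k,q_k))$ of $\Omega$ has the \emph{position}
$x=(x_1,\dots,x_k)$ and the \emph{defect}
\[
\Delta(\omega)=q_0(x)+q_1(x)+\dots+q_k(x)\in\Z_2 .
\]
Our constraint is the relation $R=\{\omega\in\Omega\mid\Delta(\omega)=0\}$. Let
\[
Y=\{(\omega_1,\omega_2,d)\in\Omega\times\Omega\times\Z_3\mid
\omega_1\notin R\text{ or }\omega_2\notin R\text{ or }d=0\},
\]
with coordinate maps $y_1,y_2\colon Y\to\Omega$ and $y_3\colon Y\to\Z_3$.

\begin{definition}
The condition $\Sigma_k$ has an $E$-ary symbol $h$ and, for each
$\sigma\in\{\lambda,\rho\}$, a $Y$-ary symbol $g_\sigma$ and two $R$-ary symbols
$f_{\sigma,1},f_{\sigma,2}$. Its identities are, for both $\sigma$,
\[
g_\sigma^{y_3}\approx h^\sigma,\qquad
g_\sigma^{p_j\circ y_i}\approx f_{\sigma,i}^{p_j}
\quad(i\in\{1,2\},\ 0\leq j\leq k).
\]
\end{definition}

\begin{lemma}\label{lem:nontrivial}
The condition $\Sigma_k$ is non-trivial.
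\end{lemma}

\begin{proof}
Suppose that points witnessing triviality have been chosen, with $e\in E$ for $h$
and $(\omega_1,\omega_2,d)\in Y$ for $g_\sigma$. Then $\omega_i$ has the same
components as the point chosen for $f_{\sigma,i}$, so $\omega_1,\omega_2\in R$.
Hence $\sigma(e)=d=0$. This holds for both $\sigma$, which contradicts
$\lambda(e)\neq\rho(e)$.
\end{proof}

We chose $R$ for its symmetries. For $q\in\cF$ and $c\in\Z_2^k$, let $c*q$ be the
function $z\mapsto q(z+c)$. Let $q[j{:=}b]\in\cF_j$ arise from $q$ by fixing the
$j$-th argument to~$b$. For $c\in\Z_2^k$ and $u=(u_1,\dots,u_k)\in\cF^k$, define
permutations of $\Omega$ by
\begin{align*}
T_c\bigl(q_0,(x_j,q_j)_j\bigr)&=\bigl(c*q_0,\ (x_j+c_j,\ c*q_j)_j\bigr),\\
M_u\bigl(q_0,(x_j,q_j)_j\bigr)&=
\bigl(q_0+u_1+\dots+u_k,\ (x_j,\ q_j+u_j[j{:=}x_j])_j\bigr).
\end{align*}
Let $\Gamma$ be the group they generate. Writing $\mathbf 1_j$ for the $j$-th
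unit vector, put
\[
\Gamma_0=\{M_u\mid u\in\cF^k\},\qquad
\Gamma_j=\{M_uT_c\mid u\in(\cF_j)^k,\ c\in\{0,\mathbf 1_j\}\}\quad(j\in[k]).
\]

\begin{lemma}\label{lem:group}
\leavevmode
\begin{enumerate}
\item Every $\gamma\in\Gamma$ preserves $\Delta$ and acts componentwise, that is,
$p_j(\gamma\omega)$ depends only on $p_j(\omega)$.
\item $\Gamma_0,\dots,\Gamma_k$ are abelian normal subgroups of $\Gamma$.
\item Elements of $\Omega$ with the same position and the same defect lie in one
orbit of $\Gamma_0$. Elements with the same defect lie in one orbit of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The generators act componentwise by definition. They preserve $\Delta$
because $(c*q)(x+c)=q(x)$ and $u_j[j{:=}x_j](x)=u_j(x)$.

(2) We have $T_cT_{c'}=T_{c+c'}$ and $M_uM_{u'}=M_{u+u'}$. Moreover,
$T_cM_uT_c=M_{c*u}$, where $c*u=(c*u_1,\dots,c*u_k)$; this follows from
$c*(u_j[j{:=}x_j+c_j])=(c*u_j)[j{:=}x_j]$. So $\Gamma_0$ is abelian and normal.
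The space $\cF_j$ consists of the functions fixed by translation by
$\mathbf 1_j$. Hence $T_{\mathbf 1_j}$ commutes with $M_u$ for $u\in(\cF_j)^k$,
and $\Gamma_j$ is an abelian subgroup. It is normalized by each $T_c$, since
$\cF_j$ is closed under translations. It is normalized by each $M_u$, since
\[
M_uT_{\mathbf 1_j}M_u=M_{u+\mathbf 1_j*u}\,T_{\mathbf 1_j}
\quad\text{and}\quad u+\mathbf 1_j*u\in(\cF_j)^k.
\]

(3) Let $\omega,\omega'$ have position $x$, equal defects, and functions $q_j$
and $q_j'$, respectively. Put $r_j=q_j+q_j'$ and $r=r_0+\dots+r_k$, so that
$r(x)=0$. For $j\in[k]$, let $r^{(j)}(z)=r(z)$ if $j$ is the first coordinate in
which $z$ differs from $x$, and $r^{(j)}(z)=0$ otherwise. Then
$r=r^{(1)}+\dots+r^{(k)}$ and $r^{(j)}[j{:=}x_j]=0$. For $u_j=r_j+r^{(j)}$ we get
$u_j[j{:=}x_j]=r_j$ and $u_1+\dots+u_k=r_0$. Thus $M_u\omega=\omega'$. The second
claim follows by first applying some $T_c$.
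\end{proof}

\section{There is no \texorpdfstring{$k$}{k}-dependent separation}\label{sec:gap}

For a set $A$ we identify $\Omega^A$ with
$\Omega_0^A\times\dots\times\Omega_k^A$, so that its subsets are $(k+1)$-ary
relations. For $\tau\in\Omega^A$, let $\Def(\tau)=\{w\in A\mid\tau(w)\notin R\}$.
Put $Q_n=\{0,1\}^n$.

\begin{theorem}\label{thm:gap}
For all $N\geq1$ and $0<\theta<1$ there is an $n$ with the following property. If
$K\subseteq\Omega^{Q_n}$ contains every $\tau$ with $\Def(\tau)=\emptyset$ and
shatters no $N$-grid, then $K$ contains some $\tau$ with
$|\Def(\tau)|>\theta\,2^n$.
\end{theorem}

Throughout this section, assume that the statement fails for some $N$ and
$\theta$. We pass to a minimal family of counterexamples and show that in it the
defect set can always be enlarged by a fixed proportion of its complement.

\subsection{A minimal family of counterexamples}

Let $Q=\{0,1\}^{\mathbb N}$ carry the uniform probability measure $\mu$. A map on
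$Q$ is \emph{finitary} if it depends on only finitely many coordinates. Let $\cT$
be the countable set of finitary maps $Q\to\Omega$, again viewed as a product of
$k+1$ sets. Let $\cG$ and $\cG_j$ be the groups of finitary maps from $Q$ to
$\Gamma$ and to $\Gamma_j$, respectively. The group $\cG$ acts on $\cT$
pointwise, and each $\cG_j$ is an abelian normal subgroup of $\cG$.

Call $K\subseteq\cT$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $K$ contains every $\tau\in\cT$ with $\Def(\tau)=\emptyset$,
\item[(A2)] $\mu(\Def(\tau))\leq\theta$ for every $\tau\in K$, and
\item[(A3)] $K$ shatters no $N$-grid.
\end{enumerate}
A violation of any of these conditions is witnessed by finitely many elements
of~$\cT$. Hence the admissible sets form a closed subset of the compact space
$2^{\cT}$. This subset is $\cG$-invariant by Lemma~\ref{lem:group}(1).

It is also non-empty. Indeed, for each $n$ we have a counterexample
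$K_n\subseteq\Omega^{Q_n}$, which we view as a set of maps depending on the first
$n$ coordinates of~$Q$. Let $K$ be an accumulation point of $(K_n)_n$. Any finite
subset of $\cT$ is contained in $\Omega^{Q_n}$ for all large $n$, and $K$ agrees
on it with $K_n$ for infinitely many~$n$. So $K$ is admissible.

By Zorn's lemma there is a minimal non-empty, closed, $\cG$-invariant family
$\cM$ of admissible sets. A finite subset or an element of $\cT$ is
\emph{realized} if it lies in some member of $\cM$. Being realized is preserved
by $\cG$.

\subsection{Recurrence}

\begin{lemma}\label{lem:recurrence}
Let $\cS\subseteq\cT$ be finite and realized, let $0\leq j\leq k$, and let $I$ be
a finite non-empty set. Let $\gamma_{i,\nu}\in\cG_j$ for $i\in I$ and $\nu\geq1$.
Then there is a finite non-empty set $L$ of positive integers such that, with
$\gamma_{i,L}=\prod_{\nu\in L}\gamma_{i,\nu}$, the set
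$\bigcup_{i\in I}\gamma_{i,L}\,\cS$ is realized.
\end{lemma}

\begin{proof}
The members of $\cM$ containing $\cS$ form a non-empty open subset of $\cM$. The
union of its translates is open and invariant, so it equals $\cM$ by minimality.
By compactness there are $\zeta_1,\dots,\zeta_r\in\cG$ such that every member of
$\cM$ contains one of the sets $\zeta_c\,\cS$. Fix $K\in\cM$. For every
$\gamma\in\cG$ we have $\gamma^{-1}K\in\cM$, so we can give $\gamma$ a colour
$c\in[r]$ with $\gamma\zeta_c\,\cS\subseteq K$.

Take $m$ from Theorem~\ref{thm:HJ} for the alphabet $[r]\times I$ and $r$
colours. Give a word $((c_\nu,i_\nu))_{\nu\in[m]}$ the colour of
\[
\prod_{\nu\in[m]}\zeta_{c_\nu}\,\gamma_{i_\nu,\nu}\,\zeta_{c_\nu}^{-1}.
\]
All $m$ factors lie in $\cG_j$, and hence commute. A monochromatic line therefore
yields a non-empty $L\subseteq[m]$ and some $\gamma\in\cG_j$ such that the
elements $\gamma\zeta_c\gamma_{i,L}\zeta_c^{-1}$, for $(c,i)\in[r]\times I$, all
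have the same colour $c_0$. Taking $c=c_0$ gives
$\gamma\zeta_{c_0}\gamma_{i,L}\,\cS\subseteq K$ for all $i\in I$. So
$(\gamma\zeta_{c_0})^{-1}K\in\cM$ contains the required set.
\end{proof}

\subsection{Enlarging the defect set}

For $q\in\cF$ and $x\in\Z_2^k$, let
$\langle q,x\rangle=(q,(x_1,0),\dots,(x_k,0))\in\Omega$. Its defect is $q(x)$. We
treat elements of $\Z_2$ as constant functions in $\cF$, and apply all notation
pointwise to maps on $Q$.

\begin{lemma}\label{lem:increment}
If $\tau\in\cT$ is realized, then some realized $\tau'\in\cT$ satisfies
\[
1-\mu(\Def(\tau'))=\bigl(1-2^{-kN-1}\bigr)\bigl(1-\mu(\Def(\tau))\bigr).
\]
\end{lemma}

\begin{proof}
Let $D=\Delta\circ\tau\colon Q\to\Z_2$. By Lemma~\ref{lem:group}(3), some element
of $\cG$ maps $\tau$ to $\langle D,0\rangle$, so $\langle D,0\rangle$ is
realized. Call a coordinate function of $Q$ \emph{fresh} if none of the finitely
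many finitary maps chosen so far depends on it.

\emph{Step 1: the points of the grid.} We construct finitary maps
$\xi_{j,i}\colon Q\to\Z_2$, for $j\in[k]$ and $i\in[N]$. They will be independent
uniform bits, jointly independent of $D$, such that
\[
\cS=\{\langle D,\xi_a\rangle\mid a\in[N]^k\},\qquad
\text{where }\xi_a=(\xi_{1,a_1},\dots,\xi_{k,a_k}),
\]
is realized. We treat $j=1,\dots,k$ in turn. Suppose that the set of all maps
\[
\langle D,(\xi_{1,a_1},\dots,\xi_{j-1,a_{j-1}},0,\dots,0)\rangle
\]
is realized. Choose pairwise distinct fresh coordinates $\varepsilon_{i,\nu}$,
for $i\in[N]$ and $\nu\geq1$. Apply Lemma~\ref{lem:recurrence} to the elements
$T_{\varepsilon_{i,\nu}\mathbf 1_j}\in\cG_j$, and put
$\xi_{j,i}=\sum_{\nu\in L}\varepsilon_{i,\nu}$. Since
$T_c\langle D,x\rangle=\langle D,x+c\rangle$, this completes stage~$j$.

\emph{Step 2: the subsets of the grid.} For $a\in[N]^k$, let $Z_a\colon Q\to\Z_2$
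be the indicator of the event that $D=0$ and, for all $j$ and $i$, we have
$\xi_{j,i}=1$ exactly when $i=a_j$. This event has measure $2^{-kN}\mu(D=0)$. For
$W\subseteq[N]^k$, put $Z_W=\sum_{a'\in W}Z_{a'}$. Let $q^*\in\cF$ be the
monomial $q^*(z)=z_1\cdots z_k$. Where $Z_{a'}=1$, the value $q^*(\xi_a)$ is $1$
exactly if $a=a'$. Consequently,
\begin{equation}\label{eq:select}
Z_W\,q^*(\xi_a)=\begin{cases}Z_a&\text{if }a\in W,\\0&\text{if }a\notin W.\end{cases}
\end{equation}

Let $a\notin W$. By~\eqref{eq:select}, the maps $\langle D,\xi_a\rangle$ and
$\langle D+Z_Wq^*,\xi_a\rangle$ have the same position and defect at every point.
By Lemma~\ref{lem:group}(3), there is a finitary $u_{W,a}\colon Q\to\cF^k$ such
that $M_{u_{W,a}}$ maps the former to the latter. Distinguishing the values $0$
and $1$, we see that for every finitary $\eta\colon Q\to\Z_2$
\[
M_{\eta\,u_{W,a}}\langle D,\xi_a\rangle=\langle D+\eta Z_Wq^*,\xi_a\rangle .
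\]
Choose pairwise distinct fresh coordinates $\varepsilon_\nu$, for $\nu\geq1$.
Apply Lemma~\ref{lem:recurrence} to $\cS$, the index set
$I=\{(W,a)\mid a\notin W\}$, and the elements
$M_{\varepsilon_\nu u_{W,a}}\in\cG_0$. Put $\eta=\sum_{\nu\in L}\varepsilon_\nu$
and, for all $W$ and $a$,
\[
\tau_{W,a}=\langle D+\eta Z_Wq^*,\xi_a\rangle .
\]
We obtain a single $K\in\cM$ that contains $\tau_{W,a}$ whenever $a\notin W$.

\emph{Step 3: the grid is not shattered.} The $0$-th component of $\tau_{W,a}$
depends only on $W$. For $j\in[k]$, its $j$-th component depends only on $a_j$.
By (A3), the set $K$ must therefore also contain some $\tau'=\tau_{W,a}$ with
$a\in W$. By~\eqref{eq:select}, we have $\Delta\circ\tau'=D+\eta Z_a$. The event
$\eta Z_a=1$ is contained in the event $D=0$. As $\eta$ is a uniform bit
independent of $Z_a$, its measure is $2^{-kN-1}\mu(D=0)$. The claim follows.
\end{proof}

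\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The constant map $\langle0,0\rangle$ is realized by (A1). Repeated use of
Lemma~\ref{lem:increment} gives realized maps whose defect sets have measure
arbitrarily close to~$1$. This contradicts (A2).
\end{proof}

\section{Topology is irrelevant under \texorpdfstring{$k$}{k}-dependence}\label{sec:topology}

Let $\bB$ be $\omega$-categorical, and suppose that its model-complete core $\cC$
has a pseudo-Siggers polymorphism $s$. Fix homomorphisms $\iota\colon\cC\to\bB$
and $\kappa\colon\bB\to\cC$, and a finite non-empty set $S\subseteq C$.

\subsection{Nesting the pseudo-Siggers operation}

View $E^m$ as the set of words of length $m$ over $E$. Define $E^m$-ary
polymorphisms $t_m$ of $\cC$ by letting $t_0$ be the identity and
\[
t_m(x)=s\Bigl(\bigl(t_{m-1}((x_{we})_{w\in E^{m-1}})\bigr)_{e\in E}\Bigr).
\]
So the last letter of a word selects an argument of the outermost $s$. For
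$L\subseteq[m]$, define $\delta_L\colon E^m\to\Z_3$ by
$\delta_L(w)=\sum_{i\in L}\lambda(w_i)$.

\begin{lemma}\label{lem:twin}
For every non-empty $L\subseteq[m]$ there are an $E$-ary $h\in\Pol(\cC)$ and some
$\beta\in\Aut(\cC)$ such that $h^\lambda=t_m^{\delta_L}$ and
$h^\rho=\beta\circ t_m^{\delta_L}$ on $S$.
\end{lemma}

\begin{proof}
Let $j=\max L$ and $\delta=\delta_L$, and put
\[
\delta_0(w)=\sum_{i\in L\setminus\{j\}}\lambda(w_i),\qquad
\delta'(w)=\delta_0(w)+\rho(w_j).
\]
Since $\delta(w)=\delta_0(w)+\lambda(w_j)$, the pair $(\delta,\delta')$ maps
$E^m$ into $E$. Let $h=t_m^{(\delta,\delta')}$. Then $h^\lambda=t_m^\delta$ and
$h^\rho=t_m^{\delta'}$, and it remains to show that $t_m^\delta|_S$ and
$t_m^{\delta'}|_S$ lie in one orbit.

The maps $\delta$ and $\delta'$ depend only on the first $j$ letters, so we may
also view them as maps on $E^j$; likewise, $\delta_0$ is a map on $E^{j-1}$. The
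operations $t_m^\delta$ and $t_m^{\delta'}$ arise from $t_j^\delta$ and
$t_j^{\delta'}$ by applying the endomorphism $x\mapsto s(x,\dots,x)$ to the
result $m-j$ times. Given $x\in C^{\Z_3}$, define $z\in C^{\Z_3}$ by
$z_b=t_{j-1}\bigl((x_{\delta_0(w)+b})_{w\in E^{j-1}}\bigr)$. Then
$t_j^\delta(x)=s^\lambda(z)$ and $t_j^{\delta'}(x)=s^\rho(z)$. Hence
$\alpha_1\circ t_j^\delta=\alpha_2\circ t_j^{\delta'}$, where $\alpha_1,\alpha_2$
are the endomorphisms from the pseudo-Siggers identity. Endomorphisms of $\cC$
preserve orbits of finite tuples, so the restrictions to $S$ of $t_m^\delta$,
$t_j^\delta$, $t_j^{\delta'}$, and $t_m^{\delta'}$ all lie in one orbit.
\end{proof}

\subsection{Small sets of arguments}

Now assume in addition that $\bB$ is $k$-dependent. Let $t\in\Pol(\cC)$ be
$A$-ary. Call $\tau\in\Omega^A$ \emph{$t$-good} if there is an $R$-ary
$f\in\Pol(\cC)$ such that
\[
f^{p_j}=t^{p_j\circ\tau}\text{ on }S\qquad\text{for all }0\leq j\leq k.
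\]
Call a subset of $A$ \emph{$t$-small} if it is contained in $\Def(\tau)$ for some
$t$-good $\tau$. In the next two lemmas it is essential that the constants do not
depend on $t$ or on its arity.

\begin{lemma}\label{lem:good}
There is an $N$ such that, for every $t\in\Pol(\cC)$, the set of $t$-good maps
contains all $\tau$ with $\Def(\tau)=\emptyset$ and shatters no $N$-grid.
\end{lemma}

\begin{proof}
If $\Def(\tau)=\emptyset$, then $\tau$ maps into $R$, and $f=t^\tau$ shows that
$\tau$ is $t$-good. For $\mathbb X\in\{\bB,\cC\}$, consider the relation
\[
K_{\mathbb X}=\bigl\{(f^{p_0}|_S,\dots,f^{p_k}|_S)\bigm|
f\colon\cC^R\to\mathbb X\text{ a homomorphism}\bigr\}
\subseteq\prod_{j=0}^kX^{S^{\Omega_j}},
\]
where minors and restrictions are defined as for operations. It is invariant
under $\Aut(\mathbb X)$. By $k$-dependence, $K_{\bB}$ shatters no $N$-grid for
some $N$.

We claim that $K_{\cC}$ is the preimage of $K_{\bB}$ under $\iota$. If
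$b\in K_{\cC}$, then clearly $\iota(b)\in K_{\bB}$. Conversely, if
$\iota(b)\in K_{\bB}$, then $\kappa\iota(b)\in K_{\cC}$. As $\kappa\iota$ is an
endomorphism of $\cC$, this tuple lies in the orbit of $b$, so $b\in K_{\cC}$.
Thus $K_{\cC}$ shatters no $N$-grid. Finally, the set of $t$-good maps is the
preimage of $K_{\cC}$ under the product of the maps that send
$\pi\in\Omega_j^A$ to $t^\pi|_S$.
\end{proof}

\begin{lemma}\label{lem:density}
There is a $c>0$ such that, for every $A$-ary $t\in\Pol(\cC)$, at least
$c\cdot3^{|A|}$ vectors in $\Z_3^A$ have $t$-small support.
\end{lemma}

\begin{proof}
Take $N$ from Lemma~\ref{lem:good}, and $n$ from Theorem~\ref{thm:gap} for this
$N$ and $\theta=2/3$. Put $c=2^{-2^n}$. For any map $\varepsilon\colon A\to Q_n$,
the set
\[
\{\tau\in\Omega^{Q_n}\mid\tau\circ\varepsilon\text{ is $t$-good}\}
\]
satisfies the hypotheses of Theorem~\ref{thm:gap}. Since
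$\Def(\tau\circ\varepsilon)=\varepsilon^{-1}(\Def(\tau))$, there is a set
$P\subseteq Q_n$ with $|P|>\frac23\,2^n$ such that $\varepsilon^{-1}(P)$ is
$t$-small.

Choose $\varepsilon$ uniformly at random. As $Q_n$ has $1/c$ subsets, there is a
fixed $P$ of density $p>2/3$ such that $\varepsilon^{-1}(P)$ is $t$-small with
probability at least~$c$. The set $\varepsilon^{-1}(P)$ contains each element of
$A$ independently with probability~$p$. Keep each of its elements independently
with probability $2/(3p)$. The resulting set is distributed like the support of a
uniformly random vector in $\Z_3^A$. Subsets of $t$-small sets are $t$-small, so
the claim follows.
\end{proof}

\subsection{Identities in \texorpdfstring{$\bB$}{B}}

\begin{proposition}\label{prop:local}
$\Pol(\cC)$ satisfies $\Sigma_k$ on $S$.
\end{proposition}

\begin{proof}
Take $c$ from Lemma~\ref{lem:density}, an integer $m\geq1/c$, and $t=t_m$. Let
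$\cV\subseteq\Z_3^{E^m}$ be the set of vectors with $t$-small support. The $m+1$
translates $\delta_{[i]}+\cV$, for $0\leq i\leq m$, each have density at least
$c$, so two of them intersect. Hence there are $i<j$ and $v_1,v_2\in\cV$ such
that, for $L=\{i+1,\dots,j\}$,
\[
\delta_L=\delta_{[j]}-\delta_{[i]}=v_1-v_2 .
\]
Choose $t$-good maps $\tau_1$ and $\tau_2$ whose defect sets contain the supports
of $v_1$ and $v_2$, respectively. Let $f_{\lambda,1}$ and $f_{\lambda,2}$ witness
that they are $t$-good. If $\delta_L(w)\neq0$, then $\tau_1(w)\notin R$ or
$\tau_2(w)\notin R$. So $(\tau_1,\tau_2,\delta_L)$ maps $E^m$ into $Y$, and we
may put $g_\lambda=t^{(\tau_1,\tau_2,\delta_L)}$. On $S$ we have
\[
g_\lambda^{y_3}=t^{\delta_L},\qquad
g_\lambda^{p_j\circ y_i}=t^{p_j\circ\tau_i}=f_{\lambda,i}^{p_j}
\quad(i\in\{1,2\},\ 0\leq j\leq k).
\]
Take $h$ and $\beta$ from Lemma~\ref{lem:twin}, and put
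$g_\rho=\beta\circ g_\lambda$ and $f_{\rho,i}=\beta\circ f_{\lambda,i}$. On $S$
we then have $g_\lambda^{y_3}=h^\lambda$ and
$g_\rho^{y_3}=\beta\circ t^{\delta_L}=h^\rho$. The remaining identities for
$\rho$ follow from those for $\lambda$ by applying~$\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:nontrivial} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is
immediate. Theorem~\ref{thm:quoted} gives (3)$\Rightarrow$(4) and
(4)$\Rightarrow$(5). If (5) holds, then by Proposition~\ref{prop:local} the
polymorphisms of the model-complete core satisfy $\Sigma_k$ on every finite set.
Now (1) follows from Lemma~\ref{lem:compact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homogeneous} and Corollary~\ref{cor:growth}]
In Theorem~\ref{thm:homogeneous}, the structure is $\omega$-categorical, and it
is $k$-dependent for some $k$ by Lemma~\ref{lem:dependent}(2). In
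Corollary~\ref{cor:growth}, it is $(d+1)$-dependent by
Lemma~\ref{lem:dependent}(1). In both cases Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Limits of the result}

By Theorem~\ref{thm:main}, an $\omega$-categorical counterexample to Question~(1)
is not $k$-dependent for any $k$. By Corollary~\ref{cor:growth}, for every $d$ it
has more than $2^{n^d}$ orbits of $n$-tuples for all large $n$.
Theorem~\ref{thm:known}(b) shows that this is sharp for bounds required at
infinitely many $n$. We do not know whether, for every superpolynomial $f$, some
counterexample has at most $2^{f(n)}$ orbits for \emph{all} large~$n$.

An elementary example shows that the target $\Proj$ cannot be replaced by an
arbitrary clone on a finite set, even in Theorem~\ref{thm:homogeneous}.

\begin{proposition}
Let $\mathscr M=\Pol(\{0,1\};\leq,\{0\},\{1\})$. Then $\Pol(\mathbb Q;<)$ has a
minion homomorphism to $\mathscr M$, but no uniformly continuous one.
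\end{proposition}

\begin{proof}
For an $A$-ary polymorphism $f$ and $a\in\{0,1\}^A$, let $f_a(x,y)$ be the value
of $f$ with $x$ at the positions where $a$ is $1$, and $y$ elsewhere. Put
$\xi(f)(a)=1$ if
\[
\exists y\ \forall z\ \exists x>y\colon\ f_a(x,y)>f(z,\dots,z),
\]
and $\xi(f)(a)=0$ otherwise. Then $\xi$ commutes with minors, and $\xi(f)$ maps
the two constant tuples to $0$ and $1$, respectively. If $a\leq a'$ and $x>y$,
then $f_a(x,y)<f_{a'}(x+1,y+1)$. So $\xi(f)$ is monotone and lies in
$\mathscr M$.

Now let $\xi$ be any minion homomorphism to $\mathscr M$, and suppose that on
binary operations $g$ it depends only on $g|_S$, for a finite $S$. For large $m$
and $0\leq i\leq m$, let $g_i(x,y)=(1-\frac im)x+\frac imy$. For $i<m$, the map
\[
(x,y,z)\mapsto\bigl(1-\tfrac im\bigr)x-\tfrac1my+\tfrac{i+1}mz
\]
preserves $<$ on $S^3$. By density of $\mathbb Q$ and transitivity of $<$, it
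extends point by point from $S^3$ to a polymorphism $f_i$. On $S$ we have
$f_i(x,y,y)=g_i(x,y)$ and $f_i(x,x,y)=g_{i+1}(x,y)$. Hence
\[
\xi(g_i)(1,0)=\xi(f_i)(1,0,0)\leq\xi(f_i)(1,1,0)=\xi(g_{i+1})(1,0).
\]
But $g_0$ and $g_m$ are the two projections, and the identity is the only unary
member of $\mathscr M$. So $\xi(g_0)(1,0)=1$ and $\xi(g_m)(1,0)=0$, a
contradiction.
\end{proof}

\appendix
\section{A smaller condition for homogeneous structures}\label{sec:appendix}

For reducts of homogeneous structures, one application of the Hales--Jewett
theorem can replace Section~\ref{sec:gap}. The argument adapts the use of
monochromatic corners in multiparty communication \cite{CFL83}.

For $z\in\Z_3^k$ and $d\in\Z_3$, put
\begin{align*}
\pi_0(z)&=z_1+\dots+z_k, & \pi_j(z)&=z_j\quad(j\in[k]),\\
\pi_0'(z,d)&=z_1+\dots+z_k+d, & \pi_j'(z,d)&=z_j\quad(j\in[k]),
\end{align*}
and $\pi(z,d)=d$. The condition $\Sigma_k'$ has an $E$-ary symbol $h$ and, for
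$\sigma\in\{\lambda,\rho\}$, a $(\Z_3^k\times\Z_3)$-ary symbol $g_\sigma$ and a
$\Z_3^k$-ary symbol $f_\sigma$. Its identities are
\[
g_\sigma^{\pi}\approx h^\sigma,\qquad
g_\sigma^{\pi_j'}\approx f_\sigma^{\pi_j}\quad(0\leq j\leq k).
\]
In a solution by projections, the second group of identities forces $d=0$ for the
point chosen for $g_\sigma$. As in Lemma~\ref{lem:nontrivial}, it follows that
$\Sigma_k'$ is non-trivial. Together with Theorem~\ref{thm:quoted}, the next
proposition therefore implies Theorem~\ref{thm:homogeneous}.

\begin{proposition}
Let $k\geq2$, and let $\bB$ be a first-order reduct of a homogeneous structure
$\hH$ with finitely many relations, all of arity at most $k$. If the
model-complete core of $\bB$ has a pseudo-Siggers polymorphism, then $\Pol(\bB)$
satisfies $\Sigma_k'$.
\end{proposition}

\begin{proof}
We use $\cC$, $\iota$, $\kappa$, $S$, $t_m$, and $\delta_L$ as in
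Section~\ref{sec:topology}. By Lemma~\ref{lem:compact}, it suffices to satisfy
$\Sigma_k'$ in $\Pol(\cC)$ on $S$. For a word $u\in\{0,\dots,k\}^m$, let
\[
\varphi_u=(\delta_{u^{-1}(1)},\dots,\delta_{u^{-1}(k)})\colon E^m\to\Z_3^k,
\qquad
b(u)=\bigl(\iota\circ t_m^{\pi_j\circ\varphi_u}|_S\bigr)_{0\leq j\leq k}.
\]
The tuple $b(u)$ consists of $k+1$ blocks of length $|S|^3$. Colour $u$ by the
$\Aut(\hH)$-orbit of $b(u)$. The number of colours is bounded independently of
$m$. So for a suitable $m$ there is a monochromatic line $u_0,\dots,u_k$, where
$u_j$ has the letter $j$ on a non-empty set $L$. With $\varphi=\varphi_{u_0}$ we
have $\varphi_{u_j}=\varphi+\delta_L\mathbf 1_j$ for $j\in[k]$.

Put $g_\lambda=t_m^{(\varphi,\delta_L)}$ and
$b=(\iota\circ g_\lambda^{\pi_j'}|_S)_{0\leq j\leq k}$. For each
$0\leq j\leq k$, the tuple $b$ agrees with $b(u_j)$ outside block~$j$. An atomic
formula of $\hH$ involves at most $k$ entries, and so misses some block $j$. It
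therefore has the same truth value on $b$ as on $b(u_j)$, and hence as on
$b(u_0)$. By homogeneity, $b=\alpha(b(u_0))$ for some
$\alpha\in\Aut(\hH)\subseteq\Aut(\bB)$.

Apply $\kappa$ to this equation. Since $\kappa\iota$ and $\kappa\alpha\iota$ are
endomorphisms of $\cC$, the tuples $(g_\lambda^{\pi_j'}|_S)_j$ and
$(t_m^{\pi_j\circ\varphi}|_S)_j$ lie in one orbit of $\Aut(\cC)$. Let
$\beta'\in\Aut(\cC)$ map the second to the first, and put
$f_\lambda=\beta'\circ t_m^\varphi$. Then $g_\lambda^{\pi_j'}=f_\lambda^{\pi_j}$
on $S$ for all $j$, and $g_\lambda^\pi=t_m^{\delta_L}$. With $h$ and $\beta$ from
Lemma~\ref{lem:twin}, the operations $g_\rho=\beta\circ g_\lambda$ and
$f_\rho=\beta\circ f_\lambda$ complete a solution of $\Sigma_k'$ on $S$.
\end{proof}

\begin{thebibliography}{BMO\textsuperscript{+}21}

\bibitem[AHHM21]{AHHM21}
N.~Alon, S.~Hanneke, R.~Holzman, and S.~Moran.
A theory of PAC learnability of partial concept classes.
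In \emph{FOCS}, 2021. arXiv:2107.08444.

\bibitem[BKO\textsuperscript{+}19]{BKOPP19}
L.~Barto, M.~Kompatscher, M.~Ol\v{s}\'ak, T.~Van Pham, and M.~Pinsker.
Equations in oligomorphic clones and the constraint satisfaction problem for
$\omega$-categorical structures. \emph{J. Math. Log.} 19, 2019.

\bibitem[BKT26]{BKT26}
R.~Bourneuf, A.~Kiladjian, and S.~Thomass\'e.
Ramsey obstructions to disambiguation. arXiv:2609.16359, 2026.

\bibitem[BMO\textsuperscript{+}21]{BMOOPW}
M.~Bodirsky, A.~Mottet, M.~Ol\v{s}\'ak, J.~Opr\v{s}al, M.~Pinsker, and R.~Willard.
$\omega$-categorical structures avoiding height~1 identities.
\emph{Trans. Amer. Math. Soc.} 374, 2021. Numbering as in arXiv:2006.12254.

\bibitem[Bod07]{Bod07}
M.~Bodirsky. Cores of countably categorical structures.
\emph{Log. Methods Comput. Sci.} 3, 2007.

\bibitem[BOP18]{BOP18}
L.~Barto, J.~Opr\v{s}al, and M.~Pinsker. The wonderland of reflections.
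\emph{Israel J. Math.} 223, 2018.

\bibitem[BP20]{BP20}
L.~Barto and M.~Pinsker. Topology is irrelevant (in a dichotomy conjecture for
infinite domain constraint satisfaction problems).
\emph{SIAM J. Comput.} 49, 2020.

\bibitem[BPP21]{BPP21}
M.~Bodirsky, M.~Pinsker, and A.~Pongr\'acz. Projective clone homomorphisms.
\emph{J. Symb. Log.} 86, 2021.

\bibitem[Bul17]{Bul17}
A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In \emph{FOCS}, 2017.

\bibitem[CFL83]{CFL83}
A.~Chandra, M.~Furst, and R.~Lipton. Multi-party protocols. In \emph{STOC}, 1983.

\bibitem[CPT19]{CPT19}
A.~Chernikov, D.~Palac\'in, and K.~Takeuchi. On $n$-dependence.
\emph{Notre Dame J. Form. Log.} 60, 2019.

\bibitem[FKN94]{FKN94}
U.~Feige, J.~Kilian, and M.~Naor. A minimal model for secure computation.
In \emph{STOC}, 1994.

\bibitem[FW78]{FW78}
H.~Furstenberg and B.~Weiss. Topological dynamics and combinatorial number
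theory. \emph{J. Analyse Math.} 34, 1978.

\bibitem[GJK\textsuperscript{+}22]{GJKMP}
P.~Gillibert, J.~Jonu\v{s}as, M.~Kompatscher, A.~Mottet, and M.~Pinsker.
When symmetries are not enough: a hierarchy of hard constraint satisfaction
problems. \emph{SIAM J. Comput.} 51, 2022. arXiv:2002.07054.

\bibitem[HJ63]{HJ63}
A.~Hales and R.~Jewett. Regularity and positional games.
\emph{Trans. Amer. Math. Soc.} 106, 1963.

\bibitem[KP26]{KP26}
L.~Karl and M.~Pinsker. Automatic continuity for projective clone homomorphisms.
arXiv:2611.14490, 2026.

\bibitem[She14]{She14}
S.~Shelah. Strongly dependent theories. \emph{Israel J. Math.} 204, 2014.

\bibitem[Sig10]{Sig10}
M.~Siggers. A strong Mal'cev condition for locally finite varieties omitting the
unary type. \emph{Algebra Universalis} 64, 2010.

\bibitem[Zhu20]{Zhu20}
D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM} 67, 2020.

\end{thebibliography}

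\end{document}
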